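\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\title{Global regularity of radially homogeneous solutions of the inviscid Surface Quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study solutions $\theta=|\bx|g(\alpha,t)$ of the inviscid Surface Quasi-geostrophic equation with $m$-fold symmetry, $m\ge3$. Castro, C\'ordoba and Zheng proved that a perturbation of $\theta=|\bx|$ of size $\epsilon$ in $H^{16}$ exists for a time of order $\epsilon^{-4}$. We prove that the lifespan is infinite, and that this holds for every profile in $H^2$, with no condition on its size, sign or mean. This answers a question of Elgindi and Jeong. The proof rests on a one-sided bound for the Schwarzian derivative of the flow. It also gives global regularity on the circle, for all $H^2$ data, for the generalized Constantin--Lax--Majda equation with parameter $a=2$.
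\end{abstract}

\section{Introduction}

In the inviscid Surface Quasi-geostrophic equation (SQG), a scalar $\theta:\R^2\times\R\to\R$ is carried by a velocity made of its own Riesz transforms:
\[
\pa_t\theta+\bu\cdot\nabla\theta=0,\qquad \bu=-\nabla^\perp(-\Delta)^{-1/2}\theta .
\]
Constantin, Majda and Tabak \cite{CMT} drew attention to it as a planar analogue of the three-dimensional Euler equations. Energy estimates give classical solutions for a time inversely proportional to the size of the data. In this paper we show that symmetric, radially homogeneous solutions continue for all time.

\subsection{Previous results on the lifespan of solutions}

Resnick \cite{Res} constructed global weak solutions of SQG. Examples of non-stationary global classical solutions include the rotating solutions of Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} and the travelling waves of Gravejat and Smets \cite{GS}. On the other hand, infinite energy solutions of the form $x_2g(x_1,t)$ can blow up \cite{CC}; see also \cite{HQSW}.

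Elgindi and Jeong \cite{EJ} introduced the solutions that are homogeneous of degree one and $m$-fold symmetric. Their profiles solve an equation on the circle. Theorem E of \cite{EJ} shows that blow-up for this equation, from a $C^{2,\gamma}$ profile with an additional odd symmetry, would give blow-up for a compactly supported Lipschitz solution of SQG. Whether the equation on the circle breaks down is posed there as an open problem. Castro, C\'ordoba and Zheng \cite{CCZ} treated small perturbations of $\theta=|\bx|$. Using three normal form transformations, they proved that a perturbation of size $\epsilon$ in $H^{16}$ exists, and stays of size $O(\epsilon)$, for a time of order $\epsilon^{-4}$. They also constructed travelling waves. We know of no later improvement of this lifespan.

The profile equation is a relative of the generalized Constantin--Lax--Majda equation \cite{CLM,DG,OSW}
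\begin{equation}\label{gclm}
\pa_t\omega+au\,\pa_\alpha\omega=\omega\,\pa_\alpha u,\qquad \pa_\alpha u=H\omega ,
\end{equation}
where $H$ is the Hilbert transform. It has $a=2$ and a different law for $u$. The global results for \eqref{gclm} with $a\geq1$ that we know of restrict the sign, the symmetry or the shape of the data. For $a=1$, Lei, Liu and Ren \cite{LLR} treat vorticity of one sign, and Chen \cite{Chen} treats odd data with one sign on a half period, by means of a one-point blow-up criterion. Hou, Qin and Song \cite{HQS1} prove global regularity on the circle for $a\ge1/2$ and odd data with a one-sided sign, under conditions at the zeros. In \cite{HQS2} they obtain a result of this type on the line for $a\ge2$, as well as blow-up on the line for $a$ slightly below $3/2$.

\subsection{Radially homogeneous solutions and main results}

Let $\alpha=\arg\bx\in\T=\R/2\pi\mathbb Z$. A function on $\T$ is \emph{$m$-fold symmetric} if it has period $2\pi/m$. Consider $\theta=|\bx|(C+f(\alpha,t))$, where $C\in\R$ and $f$ is real, has zero mean and is $m$-fold symmetric with $m\ge3$. In a uniformly rotating frame SQG becomes
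\begin{equation}\label{feq}
\pa_tf+C\pa_\alpha Sf=2Sf\,\pa_\alpha f-f\,\pa_\alpha Sf,\qquad
\widehat{Sf}(n)=\frac{n^2-1}{|n|(n^2-4)}\hat f(n).
\end{equation}
This is derived in \cite[Sections 2 and 3]{CCZ}, where a sign in the multiplier of \cite{EJ} is corrected. The case $C=1$ is the one studied in \cite{CCZ}, and $C=0$ is the one studied in \cite{EJ}.

\begin{thm}\label{main}
Let $m\ge3$, $s\ge2$ and $C\in\R$. For every real, $m$-fold symmetric $f_0\in H^s(\T)$ with zero mean, equation \eqref{feq} has a unique $m$-fold symmetric solution $f\in C(\R,H^s(\T))$ with $f(\cdot,0)=f_0$. It belongs to $C^k(\R,H^{s-k}(\T))$ for $0\le k<s-1/2$.

If moreover $C=1$ and $f_0\ge-1/2$, then $\|f(t)\|_{L^1}\le\sqrt{8\pi}\,\|f_0\|_{L^2}$ for all $t\in\R$.
\end{thm}

Thus the lifespan $\epsilon^{-4}$ of \cite[Theorem 1]{CCZ} becomes infinite, the smallness assumption is removed, and $H^{16}$ is replaced by $H^2$. Since $C^{2,\gamma}\subset H^2$, the blow-up assumed in \cite[Theorem E]{EJ} never occurs. The range $m\ge3$ is the natural one, because the multiplier of $S$ has a pole at $|n|=2$.

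The same argument applies to \eqref{gclm}.

\begin{thm}\label{second}
Let $a=2$ and $s\ge2$, and normalize $u$ to have zero mean. For every real $\omega_0\in H^s(\T)$, equation \eqref{gclm} has a unique solution $\omega\in C(\R,H^s(\T))$ with $\omega(\cdot,0)=\omega_0$.
\end{thm}

Some regularity is needed in Theorem \ref{second}, since there is blow-up from H\"older data with a small exponent \cite{CHH}. We do not claim that $H^2$ is optimal in either theorem. Our proofs give no rate for the growth of Sobolev norms. In particular, we do not show that the $O(\epsilon)$ bound in $H^{16}$ of \cite{CCZ} persists beyond times of order $\epsilon^{-4}$.

\subsection{Main ideas of the proofs}

We make no use of dispersion or normal forms. With $g=C+f$ and $u=-Sf$, the equation says that $g$ is transported by $2u$ and stretched by $u'$. Along trajectories $g=g_0J$, where $J^2$ is the derivative of the flow. It suffices to bound $\|g\|_{L^\infty}$, and this is done with two pointwise inequalities.

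\subsubsection{Locating a singularity: a Riccati inequality}

Along trajectories $Hg$ obeys a Riccati inequality, because a certain commutator is a sum of squares. For the velocity law of \eqref{gclm} this positivity is due to Bauer, Kolev and Preston \cite{BKP}, who used it to prove blow-up for $a=-1/2$; see also Preston and Washabaugh \cite{PW}. We adapt their idea to $S$. The outcome is that a singularity can only come from a trajectory on which $g=0$ and $J\to\infty$. This is similar in spirit to Chen's criterion \cite{Chen}.

\subsubsection{Excluding it: the Schwarzian derivative}

The function $v=u'''+4u'$ drives the Schwarzian derivative of the flow, and it is the Hilbert transform of $w=g''+g$. The main new observation is that the commutator in the evolution of $v$ is also a sum of squares. Apart from a term with an upper bound, the pair $(w,v)$ is only rescaled and rotated, and the angle of rotation is $\int g\,dt$. As long as this angle is at most $1$, we get an upper bound for $v$.

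It is classical that a one-sided bound on the Schwarzian controls cross-ratios \cite[Chapter IV]{dMvS} and is tied to the oscillation of a second order equation \cite{Neh}. Here it gives
\[
J(y_1,t)J(y_2,t)\le\frac{4}{|y_1-y_2|}
\]
for nearby labels $y_1,y_2$. If $g_0(y_1)=0$, the factor $|y_1-y_2|^{-1}$ is cancelled by $g_0(y_2)$. So $g$ is bounded near the dangerous trajectory. This keeps the angle small, and the argument closes.

\subsection{Outline of the paper}

Section \ref{sec:eq} contains the notation and the local theory. The two pointwise inequalities are proved in Section \ref{sec:pos}, and the bound on the flow in Section \ref{sec:flow}. Theorem \ref{main} is proved in Section \ref{sec:global} and Theorem \ref{second} in Section \ref{sec:gclm}.

\section{The equation of motion}\label{sec:eq}

Until Section \ref{sec:gclm}, the solution is real and $m$-fold symmetric with $m\ge3$, and $S$ annihilates constants. We write $'=\pa_\alpha$. The operators $H$ and $\Lambda=H\pa_\alpha$ have multipliers $-i\sgn n$ and $|n|$. Put
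\[
g=C+f,\qquad u=-Sf,\qquad p=u',\qquad D_t=\pa_t+2u\pa_\alpha .
\]
Then \eqref{feq} reads
\begin{equation}\label{geq}
D_tg=pg .
\end{equation}
The mean $C$ is conserved, since $\int(pg-2ug')=3\int pg=-3\int f\,\pa_\alpha Sf=0$. The equation is invariant under $(\alpha,t)\mapsto(-\alpha,-t)$, so we only consider $t\ge0$.

\begin{lem}\label{local}
Let $s\ge2$ and $g_0\in H^s$. There is a unique maximal solution $g\in C([0,T),H^s)\cap C^1([0,T),H^{s-1})$ of \eqref{geq}. If $T<\infty$, then $\sup_{t<T}\|g(t)\|_{L^\infty}=\infty$.
\end{lem}

\begin{proof}
We have $\|u\|_{H^{s+1}}\lesssim\|g\|_{H^s}$ for every $s$. From
$|\langle\xi+\eta\rangle^s-\langle\eta\rangle^s|\lesssim|\xi|(\langle\eta\rangle^{s-1}+\langle\xi\rangle^{s-1})$
and Young's inequality,
\[
\|[\langle\pa_\alpha\rangle^s,u]g'\|_{L^2}\lesssim\|\xi\hat u\|_{\ell^1}\|g\|_{H^s}+\|\langle\xi\rangle^s\hat u\|_{\ell^1}\|g'\|_{L^2}\lesssim\|g\|_{H^1}\|g\|_{H^s}.
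\]
Also $\|pg\|_{H^s}\lesssim\|g\|_{H^1}\|g\|_{H^s}$ and $\|p\|_{L^\infty}\lesssim\|g\|_{H^1}$. Hence
\begin{equation}\label{Hs}
\frac{d}{dt}\|g\|_{H^s}^2\lesssim_s\|g\|_{H^1}\|g\|_{H^s}^2 .
\end{equation}
The difference of two solutions satisfies
\[
\frac d{dt}\|g_1-g_2\|_{L^2}^2\lesssim(\|g_1\|_{H^1}+\|g_2\|_{H^1})\|g_1-g_2\|_{L^2}^2 .
\]
With these estimates, the usual mollification argument \cite[Chapter 3]{MB} gives a unique solution, which continues as long as $\|g\|_{H^s}$ is bounded. Finally, $D_tg'=-pg'+gu''$ gives
\[
\frac d{dt}\int (g')^2=2\int gg'u''\lesssim\|g\|_{L^\infty}\int(g')^2 .
\]
So a bound in $L^\infty$ gives a bound in $H^1$, and then a bound in $H^s$ by \eqref{Hs}.
\end{proof}

Since $u$ is continuous in time with values in $H^3\subset C^2$, the flow
\[
\pa_t\Phi(y,t)=2u(\Phi(y,t),t),\qquad\Phi(y,0)=y\in\R,
\]
is $C^2$ in the label $y$. It satisfies $\Phi(y+2\pi/m,t)=\Phi(y,t)+2\pi/m$. In formulas along a trajectory, functions of $(\alpha,t)$ are evaluated at $\alpha=\Phi(y,t)$, and a dot denotes the time derivative. Define
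\[
J(y,t)=\exp\int_0^tp\,d\tau,\qquad\vartheta(y,t)=\int_0^tg\,d\tau .
\]
Then
\begin{equation}\label{lag}
g=g_0(y)J,\qquad\pa_y\Phi=J^2,\qquad\int_0^{2\pi}J^2\,dy=2\pi .
\end{equation}
In particular $g$ keeps its sign on each trajectory, so $\vartheta(y,\cdot)$ is monotone.

\section{Two positive commutators}\label{sec:pos}

For $|n|\ge2$ define the even sequences
\[
e_n=\frac{3|n|}{n^2-1},\qquad d_n=|n|-e_n=\frac{|n|(n^2-4)}{n^2-1},\qquad b_n=|n|(n^2-4).
\]
For $n\ge2$ the sequence $e_n$ is decreasing and convex, with $e_2=2$ and $e_3=9/8$.

Fix $(\alpha,t)$ and write $u_n=\hat u(n,t)e^{in\alpha}$. Then $u_n=0$ for $|n|\le2$, $u_{-n}=\bar u_n$, and $f=-\sum d_nu_n$. Since $u\in H^3$, we have $\sum n^2|u_n|<\infty$, which makes all series below absolutely convergent. For $l\ge3$ put
\[
U_l=\sum_{j\ge l}u_j,\qquad E_l=\sum_{j\ge l}e_ju_j .
\]
Summation by parts gives
\begin{equation}\label{abel}
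E_3=e_3U_3-\sum_{l\ge4}(e_{l-1}-e_l)U_l,\qquad\text{where}\quad\sum_{l\ge4}(e_{l-1}-e_l)=e_3 .
\end{equation}

The commutator $[H,h_1]h_2=H(h_1h_2)-h_1Hh_2$ has the symbol $-i(\sgn(\xi+\eta)-\sgn\eta)$, where $\xi$ and $\eta$ are the frequencies of $h_1$ and $h_2$. If $\mu$ is real and $\mu(-\xi,-\eta)=-\mu(\xi,\eta)$, then
\begin{equation}\label{comm}
\sum_{\xi,\eta}\big(\sgn(\xi+\eta)-\sgn\eta\big)\mu(\xi,\eta)u_\xi u_\eta=-2\sum_{j,k>0}\mathcal M(j,k)u_j\bar u_k,
\end{equation}
where $\mathcal M$ is the symmetric kernel with $\mathcal M(j,k)=\mu(-k,j)$ for $j\le k$. Indeed, when $\eta=j>0$ the bracket vanishes unless $\xi=-k$ with $k\ge j$. It equals $-2$ if $k>j$ and $-1$ if $k=j$. The terms with $\eta<0$ are the complex conjugates of these.

\subsection{The Riccati inequality}

Let
\[
P=Hf,\qquad r=p-P=\sum_n i(\sgn n)e_nu_n=-2\Im E_3 .
\]
The function $P$ is $C^1$ in $(\alpha,t)$. Since $|\hat r(n)|=3|\hat f(n)|/(n^2-4)$ and $\sum_{n\ge3}(n^2-4)^{-1}=25/48$, we have
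\begin{equation}\label{rbound}
\|r\|_{L^\infty}\le4\|g\|_{L^\infty}.
\end{equation}

\begin{prop}\label{riccati}
At every point,
\begin{equation}\label{ric}
D_tP\le\frac23P^2-\frac12g^2-r^2+C^2 .
\end{equation}
\end{prop}

\begin{proof}
Applying $H$ to \eqref{geq} gives $D_tP=H(gp)-2[H,u]f'$. Let $\tilde r=2\Re E_3$, so that $Hp=\Lambda u=-f+\tilde r$. Cotlar's identity $H(fP)=\frac12(P^2-f^2)$ gives
\[
H(gp)=C(\tilde r-f)+\tfrac12(P^2-f^2)+rP+[H,r]f .
\]
Therefore
\begin{equation}\label{Peq}
D_tP=\tfrac12(P^2-g^2+C^2)+rP+C\tilde r-\cF,\qquad-\cF=[H,r]f-2[H,u]f' .
\end{equation}
The expression $-\cF$ has the form \eqref{comm} with $\mu(\xi,\eta)=(2\eta-e_\xi\sgn\xi)d_\eta$. Its kernel is $2jd_j+d_je_k$ for $j\le k$. Now
\[
jd_j=j^2-3-\frac3{j^2-1}=\sum_{l=3}^j\gamma_l\quad\text{with }\gamma_l\ge2l-1,
\qquad d_je_k=e_je_k\sum_{l=3}^j\frac{2l-1}3 .
\]
Hence
\[
\cF=4\sum_{l\ge3}\gamma_l|U_l|^2+\frac23\sum_{l\ge3}(2l-1)|E_l|^2 .
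\]
By \eqref{abel} and the Cauchy--Schwarz inequality,
\[
|E_3|^2\le\Big(\frac{e_3^2}5+\frac{e_3^2}7\Big)\sum_{l\ge3}(2l-1)|U_l|^2\le\frac12\sum_{l\ge3}(2l-1)|U_l|^2 .
\]
Thus $\cF\ge(8+\frac{10}3)|E_3|^2\ge\frac52(r^2+\tilde r^2)$. Insert this in \eqref{Peq}, together with $rP\le\frac16P^2+\frac32r^2$ and $C\tilde r\le\frac12C^2+\frac12\tilde r^2$.
\end{proof}

\subsection{The inequality for the third derivative of the velocity}

Let
\[
w=g''+g=C+\sum_nb_nu_n,\qquad v=Hw=u'''+4u' .
\]

\begin{prop}\label{schwarz}
In the sense of distributions,
\begin{equation}\label{wv}
D_tw=-3pw+gv,\qquad D_tv=-3pv-gw+\Sigma,
\end{equation}
where $\Sigma$ is a continuous function that satisfies
\begin{equation}\label{Sigma}
\Sigma\le6C^2-\tfrac12p^2 .
\end{equation}
\end{prop}

The proof uses an algebraic identity. For $j\ge2$ let $\sigma_j=3j+d_j=4j-e_j$, so that $\sigma_2=6$.

\begin{lem}\label{sos}
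There are numbers $c_l\ge3$, $l\ge2$, such that for all $j\ge2$ and $z\in\R$,
\begin{equation}\label{soseq}
b_j(z-2j)=\sum_{l=2}^{j-1}c_l(\sigma_j-\sigma_l)(z-\sigma_l).
\end{equation}
\end{lem}

\begin{proof}
The differences $\delta_l=\sigma_{l+1}-\sigma_l=4+e_l-e_{l+1}$ decrease with $l$ and lie in $[4,5]$. Put
\[
B_l=\frac{b_{l+1}-b_l}{\delta_l},\qquad c_2=B_2,\qquad c_l=B_l-B_{l-1}\quad(l\ge3).
\]
Then $c_2=15/\delta_2\ge3$. For $l\ge3$ we have $c_l\ge(b_{l+1}-2b_l+b_{l-1})/\delta_l=6l/\delta_l\ge3$.

Let $A_j(z)$ be the right side of \eqref{soseq}. It is affine in $z$, with slope
\[
\sum_{l=2}^{j-1}c_l(\sigma_j-\sigma_l)=\sum_{l=2}^{j-1}B_l\delta_l=b_j .
\]
So the two sides of \eqref{soseq} have the same slope, and both vanish when $j=2$. By its definition, $A_{j+1}(\sigma_j)=A_j(\sigma_{j+1})$. The left side satisfies the same relation, because
\[
b_{j+1}(\sigma_j-2j-2)=(j-2)(j+3)(2j^2+2j-1)=b_j(\sigma_{j+1}-2j).
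\]
Hence, if \eqref{soseq} holds for $j$, it holds for $j+1$ at $z=\sigma_j$, and then for all $z$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{schwarz}]
Differentiating \eqref{geq} twice gives $D_tg''=-3pg''+gu'''$. Adding \eqref{geq} gives the first equation in \eqref{wv}. We apply $H$ to it and use $Hv=-(w-C)$:
\begin{align*}
D_tv&=-2[H,u]w'-3H(pw)+H(gv)\\
&=-3pv-gw+Cg-3C\Lambda u-\cG,
\end{align*}
where
\[
-\cG=-2[H,u]w'-3[H,p](w-C)+[H,f]v .
\]
Since $f-3\Lambda u=-2\Re\sum_{j\ge3}\sigma_ju_j$, the second equation holds with
\begin{equation}\label{Sdef}
\Sigma=C^2-2C\Re\sum_{j\ge3}\sigma_ju_j-\cG .
\end{equation}

The expression $-\cG$ has the form \eqref{comm} with $\mu(\xi,\eta)=(-2\eta-3\xi+d_\xi\sgn\eta)b_\eta$. Its kernel is $b_j(\sigma_k-2j)$ for $j\le k$. This is at most $4j^2k^2$, so $\cG$ is continuous. Lemma \ref{sos} with $z=\sigma_k$ gives
\[
\cG=2\sum_{l\ge2}c_l|V_l|^2\ge6\sum_{l\ge2}|V_l|^2,\qquad V_l=\sum_{j>l}(\sigma_j-\sigma_l)u_j .
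\]
From $V_l-V_{l+1}=\delta_lU_{l+1}$ and $\delta_l\ge4$ we get $|U_l|^2\le\cG/48$ for all $l\ge3$. Also $|V_2|^2\le\cG/6$. With \eqref{abel}, this yields
\[
\Big|\sum_{j\ge3}\sigma_ju_j\Big|=|V_2+6U_3|\le\frac32\sqrt\cG,\qquad|E_3|\le2e_3\sup_l|U_l|\le\frac38\sqrt\cG .
\]
Since $4j=\sigma_j+e_j$, it follows that $|p|\le2|\sum_{j\ge3}ju_j|\le\sqrt\cG$. Now \eqref{Sdef} gives
\[
\Sigma\le C^2+3|C|\sqrt\cG-\cG\le\tfrac{11}2C^2-\tfrac12\cG\le6C^2-\tfrac12p^2 .\qedhere
\]
\end{proof}

\section{Distortion of the flow}\label{sec:flow}

Let $g$ be a solution on $[0,T)$, where $T<\infty$ and
\begin{equation}\label{short}
|C|T\le\frac1{20}.
\end{equation}
Put $W=w+iv$ and $W_0=W(\cdot,0)$, and let
\[
A=\sqrt{2\pi}\,\|W_0\|_{L^2(\T)},\qquad\ell=\frac1{m+AT}.
\]

\begin{prop}\label{distortion}
Let $I=[y_1,y_2]$ have length $0<|I|\le\ell$, and let $t_*<T$. If $|\vartheta|\le1$ on $I\times[0,t_*]$, then
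\begin{equation}\label{twopoint}
J(y_1,t)J(y_2,t)\le\frac4{|I|}\qquad\text{for }0\le t\le t_* .
\end{equation}
\end{prop}

\begin{proof}
Write $\alpha_i(t)=\Phi(y_i,t)$ and $I_t=[\alpha_1,\alpha_2]$. By symmetry $|I_t|\le2\pi/m\le2\pi/3$. By \eqref{lag} and the Cauchy--Schwarz inequality,
\begin{equation}\label{Abound}
\int_I|W_0|J\,dy\le A .
\end{equation}

\medskip
\noindent\emph{Step 1: an upper bound for $v$.} By \eqref{wv}, the function $W\in C([0,T),L^2)$ solves the linear transport equation
\[
D_tW=-(3p+ig)W+i\Sigma .
\]
The velocity is $C^2$ in space and the other coefficients are continuous, so $W$ is given by integration along characteristics. Taking imaginary parts, we have for each $t$ and almost every $y$
\[
v=J(t)^{-3}\Im\big(e^{-i\vartheta(t)}W_0\big)+\int_0^t\frac{J(\tau)^3}{J(t)^3}\cos\big(\vartheta(t)-\vartheta(\tau)\big)\Sigma(\tau)\,d\tau .
\]
Let $y\in I$ and $t\le t_*$. Since $\vartheta$ is monotone in time, $|\vartheta(t)-\vartheta(\tau)|\le1$, and the cosine lies in $[\frac12,1]$. By \eqref{Sigma}, the integral is at most
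\[
\zeta(t)=\int_0^t\frac{J(\tau)^3}{J(t)^3}\Big(6C^2-\frac14p(\tau)^2\Big)d\tau .
\]
We claim that $\zeta\le|C|$. This is clear if $C=0$. Otherwise, note that $\zeta(0)=0$ and
\[
\dot\zeta=-3p\zeta+6C^2-\tfrac14p^2\le6C^2+9\zeta^2 .
\]
So $\dot\zeta\le15C^2$ whenever $0\le\zeta\le|C|$. Since $15C^2T<|C|$ by \eqref{short}, $\zeta$ cannot reach $|C|$. Thus, for $t\le t_*$ and almost every $y\in I$,
\begin{equation}\label{vbound}
v\le J^{-3}|W_0|+|C| .
\end{equation}

\medskip
\noindent\emph{Step 2: a quadratic form stays coercive.} Given a real $\phi\in H^1_0(I)$, define $\psi(\cdot,t)\in H^1_0(I_t)$ by $\psi(\Phi(y,t),t)=J(y,t)\phi(y)$. Let
\[
Q(t)=\int_{I_t}\big((\psi')^2-\psi^2\big)d\alpha=\int_I\big((\pa_y\phi+\phi\,\pa_y\log J)^2-J^4\phi^2\big)dy .
\]
Since $|I_t|\le2\pi/3$, Poincar\'e's inequality gives $\int(\psi')^2\ge\frac94\int\psi^2$. Hence
\[
Q\ge\frac59\int_{I_t}(\psi')^2\,d\alpha\ge\int_{I_t}\psi^2\,d\alpha .
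\]
Using $\pa_t\log J=p$ and $\pa_t\pa_y\log J=J^2u''$, we find
\[
\dot Q=\int_{I_t}\big(2u''\psi\psi'-4u'\psi^2\big)d\alpha=-\int_{I_t}v\psi^2\,d\alpha .
\]
As $\psi^2d\alpha=J^4\phi^2dy$, the bounds \eqref{vbound} and \eqref{Abound} give $\dot Q\ge-A\|\phi\|_{L^\infty}^2-|C|Q$. Moreover
\[
Q(0)\ge\frac59\int_I(\pa_y\phi)^2\,dy\ge\frac{20}{9|I|}\|\phi\|_{L^\infty}^2 .
\]
Since $\frac{20}9e^{-1/20}>2$ and $AT\le1/|I|$, we obtain
\begin{equation}\label{coercive}
Q(t)\ge e^{-|C|T}Q(0)-AT\|\phi\|_{L^\infty}^2\ge\frac{\|\phi\|_{L^\infty}^2}{|I|}\qquad(t\le t_*).
\end{equation}

\medskip
\noindent\emph{Step 3: a bound for the Green function.} For $\beta\in I_t$ let
\[
\Gamma(\beta)=\frac{\sin(\beta-\alpha_1)\sin(\alpha_2-\beta)}{\sin(\alpha_2-\alpha_1)}\ge0 .
\]
Fix $t\le t_*$ and an interior point $\beta=\Phi(y,t)$. Choose $\phi$ so that, at this time $t$,
\[
\psi(\alpha)=\frac{\sin(\alpha-\alpha_1)}{\sin(\beta-\alpha_1)}\quad\text{on }[\alpha_1,\beta],\qquad
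\psi(\alpha)=\frac{\sin(\alpha_2-\alpha)}{\sin(\alpha_2-\beta)}\quad\text{on }[\beta,\alpha_2].
\]
Then $\phi(y)=1/J(y,t)$ and $Q(t)=\cot(\beta-\alpha_1)+\cot(\alpha_2-\beta)=1/\Gamma(\beta)$. So \eqref{coercive} gives
\begin{equation}\label{green}
\Gamma(\Phi(y,t))\le|I|\,J(y,t)^2 .
\end{equation}

\medskip
\noindent\emph{Step 4: the two-point estimate.} The function $\Gamma$ solves $\Gamma'''+4\Gamma'=0$. At the endpoints we have $\Gamma=0$, $\Gamma''=-2\cot(\alpha_2-\alpha_1)$ and $\Gamma'(\alpha_1)=1=-\Gamma'(\alpha_2)$. Integrating by parts,
\begin{align*}
\int_{I_t}\Gamma v\,d\alpha&=p(\alpha_1)+p(\alpha_2)-2\cot(\alpha_2-\alpha_1)\big(u(\alpha_2)-u(\alpha_1)\big)\\
&=\frac d{dt}\log\frac{J(y_1,t)J(y_2,t)}{\sin(\alpha_2-\alpha_1)} .
\end{align*}
Also $\Gamma\le\frac12\tan(|I_t|/2)\le\sqrt3/2$, so $\int_{I_t}\Gamma\le2$. By \eqref{vbound}, \eqref{green} and \eqref{Abound},
\[
\int_{I_t}\Gamma v\,d\alpha\le|I|\int_I|W_0|J\,dy+2|C|\le A|I|+2|C| .
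\]
The time integral of the right side is at most $11/10$. Since $|I|\le1/3$, we conclude that
\[
J(y_1,t)J(y_2,t)\le\frac{e^{11/10}}{\sin|I|}\le\frac4{|I|}.\qedhere
\]
\end{proof}

\section{Global wellposedness}\label{sec:global}

Suppose that the maximal time $T$ of Lemma \ref{local} is finite. After moving the initial time close to $T$, we may assume \eqref{short}. Let
\[
M(t)=1+\sup_{0\le\tau\le t}\|g(\tau)\|_{L^\infty}.
\]

\begin{df}
A label $y$ is \emph{critical} if $P\ge1/(T-t)$ on its trajectory for all $t\in[0,T)$.
\end{df}

We bound $g$ near each label, treating the two kinds of label separately. The constants $K,K_1,\dots$ may depend on the solution and on the label, but not on $t$.

\subsection{Non-critical labels}

\begin{lem}\label{noncritical}
If $y_*$ is not critical, it has a neighborhood $N$ such that $|g(\Phi(y,t),t)|\le KM(t)^{1/2}$ for all $y\in N$ and $t<T$.
\end{lem}

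\begin{proof}
By continuity there are $t_1<T$, $T'\in(T,2T)$ and a neighborhood $N$ of $y_*$ such that $P<1/(T'-t_1)$ at time $t_1$ for all labels in $N$. The function $B(t)=1/(T'-t)$ is at least $10|C|$ by \eqref{short}, so $\dot B=B^2>\frac23B^2+C^2$. Comparison with \eqref{ric} shows that $P\le B\le1/(T'-T)$ for $t\ge t_1$. Hence there is $L\ge1$ such that
\[
R:=L-P\ge1\qquad\text{on }N\times[0,T).
\]

We have $P^2\le R^2+L^2$, so \eqref{ric} gives $\dot R\ge r^2-\frac23R^2-\frac23L^2-C^2$. Also $\dot J/J=L-R+r$. Therefore
\[
\frac d{dt}\log\frac J{R^{1/2}}\le L-R+\Big(r-\frac{r^2}{2R}\Big)+\frac R3+\frac{L^2}3+\frac{C^2}2\le L+\frac{L^2}3+\frac{C^2}2,
\]
because the term in parentheses is at most $R/2$. Thus $J\le K_1R^{1/2}$ on $N\times[0,T)$ for some $K_1\ge1$.

Fix $t<T$ and let $R_*=L+4M(t)$. If $J>K_1R_*^{1/2}$ at some time $\tau\le t$, then $R>R_*$ at that time, and $\dot J<0$ by \eqref{rbound}. Since $J=1$ initially, it follows that $J\le K_1R_*^{1/2}$ on $[0,t]$. The lemma follows from $g=g_0J$.
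\end{proof}

\subsection{Critical labels}

\begin{lem}\label{zero}
If $y_*$ is critical, then $g_0(y_*)=0$ and $\inf_{t<T}J(y_*,t)>0$.
\end{lem}

\begin{proof}
On this trajectory $P>0$, and $|C|\le P/20$ by \eqref{short}. Using \eqref{ric} and $r+r^2/P\ge-P/4$, we get
\[
\frac d{dt}\log\frac JP\ge P+r-\frac23P+\frac{r^2}P-\frac P{400}\ge\frac P{13}\ge\frac1{13(T-t)} .
\]
Hence $J/P\to\infty$ as $t\to T$. In particular $J\to\infty$, so $J$ has a positive lower bound. If $g_0(y_*)\ne0$, then also $|g|/P\to\infty$. In that case \eqref{ric} gives $\dot P\le P^2-\frac12g^2<0$ for $t$ near $T$. This contradicts $P\to\infty$.
\end{proof}

\begin{lem}\label{critical}
If $y_*$ is critical, it has a neighborhood $N$ such that $|g(\Phi(y,t),t)|\le K$ for all $y\in N$ and $t<T$.
\end{lem}

\begin{proof}
Since $g_0\in H^2\subset C^1$, Lemma \ref{zero} shows that
\[
K=\frac{4\|g_0'\|_{L^\infty}}{\inf_{t<T}J(y_*,t)}
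\]
is finite. First choose $t_1<T$ with $K(T-t_1)\le1/4$. We have $\vartheta(y_*,t_1)=0$, because $g_0(y_*)=0$. So we can next choose $\delta\in(0,\ell]$ such that $|\vartheta(y,t_1)|\le1/4$ on $N=[y_*-\delta,y_*+\delta]$. By monotonicity, this bound holds on $N\times[0,t_1]$.

Let $t_2$ be the supremum of the times $t<T$ for which $|\vartheta|\le1$ on $N\times[0,t]$. Take $t<t_2$ and $y\in N\setminus\{y_*\}$, and apply Proposition \ref{distortion} to the interval between $y_*$ and $y$:
\[
|g(\Phi(y,t),t)|=|g_0(y)|J(y,t)\le\|g_0'\|_{L^\infty}|y-y_*|\cdot\frac4{|y-y_*|\,J(y_*,t)}\le K .
\]
For $y=y_*$ the left side is zero. Consequently $|\vartheta|\le\frac14+K(T-t_1)\le\frac12$ on $N\times[0,t_2)$. By continuity $t_2=T$, and the bound on $g$ holds for all $t<T$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Finitely many of the neighborhoods given by Lemmas \ref{noncritical} and \ref{critical} cover $[0,2\pi]$. Since $\Phi(\cdot,t)$ maps the circle onto itself and $M\ge1$ is nondecreasing, there is $K$ with
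\[
M(t)\le KM(t)^{1/2}\qquad\text{for all }t<T .
\]
So $M\le K^2$, which contradicts Lemma \ref{local}. Hence $T=\infty$. Negative times follow by reflection. The regularity in time follows by differentiating the equation, since $H^{s-k}$ is an algebra when $k<s-1/2$.

Finally, let $C=1$ and $f_0\ge-1/2$. By \eqref{lag}, $g$ stays positive and $\int g^{-2}d\alpha$ is conserved. So is $\int g\,d\alpha=2\pi$. Therefore
\[
\int_\T\big(g^{-2}+2g-3\big)d\alpha=\int_\T f^2\Big(\frac2g+\frac1{g^2}\Big)d\alpha
\]
is constant in time. At $t=0$ it is at most $8\|f_0\|_{L^2}^2$. By the Cauchy--Schwarz inequality,
\[
\|f(t)\|_{L^1}^2\le\int_\T g\,d\alpha\int_\T\frac{f^2}g\,d\alpha\le8\pi\|f_0\|_{L^2}^2 .
\]
This completes the proof.\qed

\section{The generalized Constantin--Lax--Majda equation}\label{sec:gclm}

We now prove Theorem \ref{second}. Write $g=\omega=C+f$, where $C$ is the mean, and $u=-\Lambda^{-1}f$. Then \eqref{gclm} with $a=2$ is \eqref{geq}, and Section \ref{sec:eq} applies with $m=1$. Section \ref{sec:global} used only Section \ref{sec:eq} and the estimates \eqref{rbound}, \eqref{ric} and \eqref{twopoint}, and the value of the constant in \eqref{twopoint} was irrelevant. We check these three estimates.

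\subsection{The two commutators}

The sums now run over all $n\ne0$, with $d_n=|n|$, $e_n=0$ and $b_n=|n|^3$. Thus $P=p$ and $r=\tilde r=0$, so \eqref{rbound} is trivial. Formula \eqref{Peq} holds with
\[
\cF=4\sum_{j,k\ge1}\min(j,k)^2u_j\bar u_k=4\sum_{l\ge1}(2l-1)|U_l|^2\ge0,
\]
which is the positivity found in \cite{BKP}. This gives \eqref{ric}.

Next let $w=g''$ and $v=Hw=u'''$. Since $w$ has zero mean, the computation in Proposition \ref{schwarz} gives \eqref{wv} with $\Sigma=-\cG$, where
\[
-\cG=-2[H,u]w'-3[H,p]w+[H,f]v .
\]
By \eqref{comm}, the kernel is
\[
j^3(4k-2j)=24\int_0^jz(j-z)(k-z)\,dz\qquad(j\le k).
\]
Hence
\[
\Sigma=-48\int_0^\infty z\,\Big|\sum_{j>z}(j-z)u_j\Big|^2dz\le0 .
\]

\subsection{The flow and proof of Theorem \ref{second}}

We follow the four steps of Proposition \ref{distortion}, with $\ell=1/(1+AT)$ and $|I_t|\le2\pi$. Since $\Sigma\le0$, Step 1 gives $v\le J^{-3}|W_0|$.

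In Step 2 take $Q=\int_{I_t}(\psi')^2\,d\alpha$. Then $\dot Q=-\int v\psi^2\,d\alpha\ge-A\|\phi\|_{L^\infty}^2$ and $Q(0)\ge4\|\phi\|_{L^\infty}^2/|I|$. So again $Q(t)\ge\|\phi\|_{L^\infty}^2/|I|$.

In Step 3 take $\psi$ piecewise linear with $\psi(\beta)=1$. This gives \eqref{green} for
\[
\Gamma(\beta)=\frac{(\beta-\alpha_1)(\alpha_2-\beta)}{\alpha_2-\alpha_1}.
\]
Step 4 becomes
\[
\frac d{dt}\log\frac{J(y_1,t)J(y_2,t)}{\alpha_2-\alpha_1}=\int_{I_t}\Gamma u'''\,d\alpha\le A|I| .
\]
Thus \eqref{twopoint} holds with $2\pi e$ in place of $4$. The argument of Section \ref{sec:global} now shows that the solution is global.\qed

\end{document}
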